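\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theo]{Definition}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\PSp}{PSp}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Prym}{Prym}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Teich}{Teich}
\DeclareMathOperator{\Ima}{Im}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\CR}{\mathcal R}
\newcommand{\A}{\mathcal A}
\newcommand{\M}{\mathcal M}
\newcommand{\G}{\mathbf G}

\title{The range of uniqueness of the Prym map}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\CR_g$ be the moduli space of unbranched double covers of genus $g$ curves. Serv\'an proved that the Prym map is the only nonconstant holomorphic orbifold map $\CR_g\to\A_h$ with $h\le g-1$. We show that for $h\le 4^{g-300}$ every such map is, up to isogeny, a product of a constant, Jacobians and Prym varieties, unless $3\mid g$ and $h\ge(2g-2)3^g$. When $3\mid g$, a Heisenberg cover gives a new map of dimension exactly $(2g-2)3^g$. Allowing all polarization types, this determines the optimal range exactly for large $g$ divisible by $3$, and up to a factor $O(g)$ for the other $g$.
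\end{abstract}
\maketitle

\section{Introduction}

A smooth complex curve $C$ of genus $g$ with a nonzero class $\eta\in H^1(C,\Z/2\Z)$ determines two abelian varieties: $\Jac(C)$, of dimension $g$, and $\Prym(C,\eta)$, of dimension $g-1$. Both vary holomorphically over the moduli space $\CR_g$ of such pairs. Answering a conjecture of Farb \cite{Fa}, Serv\'an \cite{Se} proved that for $g\ge4$ and $h\le g-1$ the only nonconstant holomorphic map of orbifolds $\CR_g\to\A_h$ is $\Prym$. We ask how large $h$ must be before a third construction appears.

\medskip\noindent\textbf{Standard maps.}
Let $\A_{h,\delta}$ be the moduli space of $h$-dimensional abelian varieties with a polarization of type $\delta$. By an \emph{orbifold map} $\CR_g\to\A_{h,\delta}$ we mean a map covered by a holomorphic map from Teichm\"uller space to Siegel space. This includes both orbifold structures on $\CR_g$ studied in \cite{Se}, and the effective orbifolds left open there. Call the map \emph{standard} if, over some finite \'etale cover of $\CR_g$, its family of abelian varieties is isogenous to
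\[ B\times\Jac(C)^m\times\Prym(C,\eta)^n \]
for a fixed abelian variety $B$ and some $m,n\ge0$.

\begin{theo}[\textbf{Rigidity}]\label{main}
Let $F:\CR_g\to\A_{h,\delta}$ be an orbifold map with $h\le4^{g-300}$. Then either $F$ is standard, or $3\mid g$ and $h\ge(2g-2)3^g$.
\end{theo}

\begin{theo}[\textbf{Nonstandard maps}]\label{examples}
Let $g\ge6$. There is a nonstandard orbifold map with $h=(g-1)(2^{2g-1}-2)$. If $3\mid g$, there is one with $h=(2g-2)3^g$.
\end{theo}

\begin{cor}[\textbf{The optimal range}]
Let $h_0(g)$ be the least $h$ for which there is a nonstandard orbifold map $\CR_g\to\A_{h,\delta}$ for some $\delta$. For $g\ge1500$,
\[ h_0(g)=(2g-2)3^g\ \text{ if }3\mid g,\qquad 4^{g-300}<h_0(g)<g\,4^g\ \text{ if }3\nmid g. \]
\end{cor}

Requiring principal polarizations changes $h_0(g)$ by a factor of at most $8$, by Zarhin's trick. For $g\ge305$, Theorem \ref{main} contains Serv\'an's theorem (\S\ref{finish}).

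\medskip\noindent\textbf{Earlier work.}
Farb \cite{Fa} classified maps $\M_g\to\A_h$ for $h\le g$. Morris \cite{Mo} reached $h\le2g-1$ by degenerating Hodge structures to the boundary, as we also do. Zhong \cite{Zh} treated cyclic triple covers for $h\le g$. Kim and Wan \cite{KW} described the irreducible representations of $\Mod(S_g)$ of polynomial dimension by restricting them to disjoint handles. Versions of Lemma \ref{transv} for full mapping class groups over $\C$ are in \cite{Br,KW}. Our use of the classification of finite simple groups follows Kielak and Pierro \cite{KP}. Mapping class group actions on homology with Heisenberg coefficients were studied in \cite{BPS}.

\medskip\noindent\textbf{Strategy of proof.}
Section \ref{orb} sets up the monodromy and proves Theorem \ref{examples}. The proof of Theorem \ref{main} has two parts.
\begin{enumerate}
\item In Section \ref{top} we show that irreducible projective representations of genus $k$ mapping class groups with finite image and dimension at most $4^{k-3}$ come from Weil representations mod $2$ or $3$. In these, the eigenvalues of twists are given by labels on curves that satisfy a linear relation.
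\item In Section \ref{holo} we use Hodge theory to show that, wherever a small subsurface acts with infinite image, its complement acts with finite image. The lantern relation then forces the monodromy to be standard, except for one type of label when $3\mid g$. In that case we count eigenspaces.
\end{enumerate}

\noindent\textbf{What remains open.}
We do not determine $h_0(g)$ exactly when $3\nmid g$, and our results say nothing in small genus. The constant $300$ has not been optimized.

\section{Orbifold maps from $\CR_g$}\label{orb}

Fix a nonzero $\beta\in H_1(S_g,\Z/2\Z)$ and let $\Gamma$ be its stabilizer in $\Mod(S_g)$, so that $\CR_g=\Teich(S_g)/\Gamma$. A \emph{$\beta$-curve} is a simple closed curve $b$ in the class $\beta$. Put $R_b=S_g\setminus b$. A curve is \emph{ordinary} if it is nonseparating in some $R_b$. Write $H^+$ and $H^-$ for the complex symplectic and Prym representations, viewed as projective representations of $\Gamma$.

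\medskip\noindent\textbf{Monodromy.}
Let $F$ be covered by $\tilde F:\Teich(S_g)\to\mathfrak h_h$. Consider the pairs $(\gamma,A)$ with $\tilde F\gamma=A\tilde F$, where $\gamma\in\Gamma$ and $A$ lies in the arithmetic group defining $\A_{h,\delta}$. They form a group. It surjects onto $\Gamma$ by Baire's theorem and analytic continuation, and the kernel is finite. Imposing level $3$ on $\gamma$ and $A$ gives a polarized integral variation of Hodge structures (VHS) $L$ of weight one and rank $2h$ on a finite \'etale cover of $\CR_g$. Its connected algebraic monodromy group $\G$ is semisimple \cite[\S4.2]{D1}.

\begin{proof}[Proof of Theorem \ref{examples}]
Let $c$ bound a genus $3$ subsurface of $R_b$. Then $T_c$ acts trivially on $H^\pm$, so it has finite monodromy in any standard family. Now let $U$ be a local system on $S_g$ with finite monodromy, trivial along $c$ and without invariants on either side of $c$. By Mayer--Vietoris, $H_1(c,U)\to H_1(S_g,U)$ is injective. By the Picard--Lefschetz formula, a power of $T_c$ acts on $H^1(S_g,U)$ with infinite order. So a family containing $H^1(S_g,U)$ is not standard.

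This applies to $\prod\Prym(C,\eta')$, where $\eta'$ runs over $\eta^\perp\setminus\{0,\eta\}$, and gives the first map.

Let $3\mid g$, and let $\mathcal H$ be the Heisenberg group of order $3^{2g+1}$ and exponent $3$. The map $\pi_1(S_g)\to H_1(S_g,\F_3)$ lifts to $\mathcal H$, since the surface relator goes to the $g$-th power of a central element. Two lifts differ by a homomorphism to the center, so they are conjugate in $\mathcal H$. The finite group $\mathcal H\rtimes\Sp_{2g}(\F_3)$ acts on $\Q(e^{2\pi i/3})^{3^g}$ by the Schr\"odinger--Weil representation. Choose an invariant lattice $U$ with an invariant positive definite integral form. The isometry class of the resulting local system is fixed by $\Mod(S_g)$. Hence the polarized Hodge structures $H^1(C,U)/\text{torsion}$ define an orbifold map. Their rank is $(2g-2)\cdot2\cdot3^g$, and $U$ satisfies the conditions above.
\end{proof}

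\section{Topological results}\label{top}

From now on $g\ge300$. In this section $X$ is a compact connected surface of genus $k\ge200$, possibly with boundary, and $H(K)$ is the first homology of the capped surface over a field $K$. The group $\Mod(X)$ is perfect, and we use two further facts.
\begin{itemize}
\item[(F1)] It has no proper subgroup of index less than $2^{k-1}(2^k-1)$ \cite{BGP}.
\item[(F2)] Its projective representations of dimension less than $2k$, over any field, are trivial \cite{KP}.
\end{itemize}

\subsection{Generators}
Model $S_g$ on $y^2=x(x^{2g}-1)$. For $j\in\Z/2g$, let $c_j$ be the preimage of the arc of the unit circle from $e^{\pi i(j-1)/g}$ to $e^{\pi ij/g}$. Let $a_0$ be the preimage of $[0,1]$, and let $e$ be a boundary curve of a neighborhood of $c_{-3}\cup c_{-2}\cup c_{-1}$. Take $\beta$ to be the class of the preimage of a generic ray from $0$ to $\infty$. Then
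\[ r=T_{a_0}^2T_{c_1}\cdots T_{c_{2g-1}} \]
lifts a rotation of the $x$-line and permutes the $c_j$ cyclically. A lift of $x\mapsto1/x$ lies in $\Gamma$ and reverses their cyclic order. Let $\Gamma_1$ be generated by the $T_{c_j}$ and $T_e$.

\begin{lemma}\label{gens}
The group $\Gamma_1$ is normal in $\Gamma$ and contains the image of every $\Mod(R_b)$. The quotient has order dividing $4$. It is generated by $T_{a_0}^2$, and also by $r$.
\end{lemma}

\begin{proof}
Let $b$ come from a ray crossing $c_0$. The twists about $c_1,\dots,c_{2g-1},e$ generate $\Mod(R_b)$ \cite[Cor.~4.16]{FM}. Together with $T_{a_0}^2$ they generate $\Gamma$ (\cite[Thm.~1]{DDPR}; see \cite[\S3.5]{Se}). Since $r$ normalizes $\langle T_{c_j}\rangle$, so does $T_{a_0}^2$, which also commutes with $T_e$. Thus $\Gamma_1$ is normal. Finally, $\Gamma$ is transitive on $\beta$-curves, and $(T_{a_0}^2T_b)^4$ is a twist in $R_b$.
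\end{proof}

\subsection{Lifting twists}\label{lifts}
An \emph{$X$-module} is a finite-dimensional projective representation of $\Mod(X)$, complex unless stated otherwise. In genus at least $4$, Dehn twists have unique conjugation-equivariant lifts to the universal central extension that satisfy all lantern relations \cite{Ge,MR}. These give linear operators $t_c$ on any $X$-module. The operator $t_c$ may be computed in any subsurface of genus at least $4$ containing $c$. If $a,d$ meet once and $f$ bounds their neighborhood, then $(t_at_d)^6=z\,t_f$, where the scalar $z$ represents a generator of the kernel of the extension.

For a subsurface $Y\subset X$, a \emph{$Y$-factor} is a composition factor under the $t_c$ with $c\subset Y$. If $Y$ is disconnected, it is an external tensor product. A module or factor is \emph{finite}, \emph{infinite} or \emph{unitary} if its projective image is finite, infinite or relatively compact.

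We often use that an irreducible module over an algebra generated by two elements satisfying quadratic equations has dimension at most $2$.

\subsection{Transvections}

\begin{lemma}\label{transv}
Let $V$ be an irreducible projective representation of dimension greater than $1$, either of $\Mod(X)$ over an algebraically closed field $K$, or of $\Gamma_1$ over $\C$. Suppose that the twists about nonseparating (respectively ordinary) curves have lifts $1+n_c$, with $n_cn_d=0$ whenever $i(c,d)=0$. Then $V\cong H(K)$, respectively $V\cong H^\pm$.
\end{lemma}

\begin{proof}
Let $\mathcal S$ be the generating curves of \cite[Cor.~4.16]{FM}, respectively those of $\Gamma_1$. Any two meet at most once, and there are intersecting $c_1,c_2\in\mathcal S$ such that no curve of $\mathcal S$ crosses both. Unipotent lifts are unique, so they satisfy the braid relation. This gives
\[ n_{c_1}+n_{c_1}n_{c_2}n_{c_1}=n_{c_2}+n_{c_2}n_{c_1}n_{c_2}. \]
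The image of this operator is killed by every $n_c$ with $c\in\mathcal S$, so it is zero. By conjugation,
\begin{equation}\label{e1}
n_cn_dn_c=-n_c
\end{equation}
for curves meeting once in $X$, respectively in some $R_b$.

Consider $\Mod(X)$. Evaluate a lantern relation and a chain relation on $\Ima n_a\neq0$, with $a$ disjoint from their supports. This shows $t_c=1+n_c$ and $z=1$, so the representation is linear. Orient $a$ and take $0\ne w\in\Ima n_a$. Since $\Mod(X\setminus a)$ fixes $w$, we may define $w_{\phi(a)}=\phi w$. If $c,d$ meet once, then $T_dT_c$ carries $d$ to $c$, and $t_dt_cw_d=n_cw_d$ by \eqref{e1}. Doing this twice shows that reversing $d$ negates $w_d$. Hence
\begin{equation}\label{e2}
n_cw_d=\hat\imath(c,d)\,w_c\qquad\text{if }i(c,d)\le1.
\end{equation}
So $V$ is a quotient of the module with basis $\mathcal S$ that \eqref{e2} defines over the free algebra on the $n_c$, $c\in\mathcal S$. Each basis vector generates this module, so its proper submodules are killed by all $n_c$. It therefore has a unique irreducible quotient. As $H(K)$ satisfies the hypotheses, $V\cong H(K)$.

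Consider $\Gamma_1$. By \eqref{e1}, $P=n_{c_1}n_{c_0}n_{c_{-1}}\cdots n_{c_3}n_{c_2}$ is an automorphism of $\Ima n_{c_1}$. Let $w$ be an eigenvector, with eigenvalue $\mu$. All of $\mathcal S$ except $c_2$ lies in one $R_b$, where the construction above gives vectors satisfying \eqref{e2} with $w_{c_1}=w$. Put $w_{c_2}=n_{c_2}w$. Then $n_{c_3}w_{c_2}$ and $n_{c_2}w_{c_3}$ are multiples of $w_{c_3}$ and $w_{c_2}$ determined by $\mu$. As before, these vectors span $V$, and $\mu$ determines $V$. Moreover each $n_c$ has rank one, so $\mu=\operatorname{tr}P$.

Conjugation by $r$ preserves this trace. By Lemma \ref{gens}, all of $\Gamma$ preserves the isomorphism class of $V$. Reversing the cycle replaces $\mu$ by $\mu^{-1}$, by \eqref{e1}, so $\mu=\pm1$. There are thus at most two such $V$, and $H^+$, $H^-$ are two of them.
\end{proof}

\begin{lemma}\label{small}
Over an algebraically closed field $K$, an irreducible $X$-module $V$ with $1<\dim V<4k-4$ is $H(K)$.
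\end{lemma}

\begin{proof}
Let $a$ be nonseparating. By (F2), at most one $(X\setminus a)$-factor is nontrivial. Let $t_a$ act on it by $\lambda$, and put $\lambda=1$ if there is none. Then $\Ima(t_a-\lambda)$ has only trivial factors, so it is a trivial module by perfectness. Thus $(t_c-1)(t_a-\lambda)=0$ when $i(a,c)=0$. For nonseparating $c$, exchanging $a$ and $c$ gives $(\lambda-1)(t_a-t_c)=0$. If $\lambda\ne1$, all these twists agree and $V$ is trivial. So $\lambda=1$, and Lemma \ref{transv} applies.
\end{proof}

\subsection{Weil modules}

\begin{defn}
Let $p\in\{2,3\}$, and let $Z_v$, $v\in H(\F_p)$, be the operators of a Schr\"odinger representation on $\C^{p^k}$, taken up to scalars. A \emph{Weil module} is an $X$-module on this space in which $\phi Z_v\phi^{-1}$ is proportional to $Z_{\phi v}$. The trivial module counts as a Weil module with $p=1$.
\end{defn}

A \emph{label} is a $\Z/p$-grading of the module, regarded as a $\Z/p$-valued operator $x$. For $p=2$ we read $x^2$ in $\Z/4$. The next lemma is analogous to the coherence of winding numbers in \cite{HJ}.

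\begin{lemma}[\textbf{Labels}]
A Weil module has a root of unity $\zeta$, of order $1,4,3$ for $p=1,2,3$, and an $\epsilon\in\{0,1\}$, zero unless $p=3$, with the following property. Each oriented curve $c$ has a label $x_c$, negated by reversing $c$, with $e^{2\pi ix_c/p}$ proportional to $Z_{\pm[c]}$, such that
\begin{equation}\label{label}
t_c=\zeta^{x_c^2-\epsilon},\qquad \sum_{c\subset\partial Y}x_c=-\epsilon\chi(Y)\quad\text{for every subsurface }Y.
\end{equation}
\end{lemma}

\begin{proof}
Let $p>1$ and let $c$ be nonseparating. Grade by the eigenvalues of $Z_{[c]}$, and call this label $x$. For a suitable $\zeta$, the operator $\zeta^{x^2}$ induces the transvection in $[c]$. So $t_c$ is proportional to $\zeta^{x^2}Z_u$ for some $u$. The perfect group $\Mod(X\setminus c)$ commutes with $t_c$ and $Z_{[c]}$. It therefore fixes $u$, so $u\in\F_p[c]$. Completing the square gives a unique shift $x_c$ of $x$ with $t_c=\mu\zeta^{x_c^2}$. By conjugacy, $\mu$ and $\zeta$ do not depend on $c$.

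All pairs of pants with nonseparating boundary curves are equivalent, so their three labels sum to the same scalar $\epsilon$. For $p=3$, replacing $x$ by $-x$ if necessary makes $\epsilon\in\{0,1\}$. For $p=2$, replacing $(x,\zeta)$ by $(x+1,-\zeta)$ if necessary makes $\epsilon=0$.

Define the label of a component of $\partial X$ by imposing the sum relation on a pair of pants whose other two curves are nonseparating. If all curves of $\partial Y$ are nonseparating or in $\partial X$, then $Y$ can be cut into pants along nonseparating curves, and the sum relation holds for $Y$. Define the label of a separating curve by the sum relation for the side it bounds. The relation for $X$ makes this antisymmetric, and the general relation follows by subtraction.

Finally, if $x_1+\dots+x_4=2\epsilon$, then
\[ \sum_{i\le4}x_i^2-\sum_{i<j\le3}(\epsilon-x_i-x_j)^2=\epsilon. \]
A lantern with seven nonseparating curves now gives $\mu=\zeta^{-\epsilon}$. A lantern with six gives the formula for any other curve.
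\end{proof}

We call $(\zeta,\epsilon)$ the \emph{type}. The lemma has these consequences.
\begin{itemize}
\item[(W1)] Labels of disjoint curves commute. Labels of separating curves are scalars, and those of a nonseparating multicurve take every joint value. The restriction to a connected subsurface is a sum of Weil modules with the same labels.
\item[(W2)] If $\epsilon=1$, then $x_c$ is a function of $t_c$ and $t_{c'}$ whenever $c\cup c'$ bounds a genus one subsurface. So the factors on a subsurface of genus $j\ge2$ have dimension $3^j$ and determine their labels. If $p=3$, $\epsilon=0$ and some boundary label is nonzero, let $c\cup c'$ bound pants with that boundary curve. The same argument shows that the module is irreducible.
\item[(W3)] Any factor on a subsurface of genus at least $4$ determines the type. Indeed, $\epsilon=0$ exactly when genus one bounding pair maps act trivially. For $p>1$ the factor is nontrivial, because the $Z_v$ have no common eigenvector. So a nonseparating twist has spectrum $\{\zeta^{-\epsilon},\zeta^{1-\epsilon}\}$ on it.
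\item[(W4)] If $a\cup a'$ bounds a genus $3$ subsurface, then $t_a=t_{a'}$.
\end{itemize}

\subsection{Representations with finite image}

\begin{prop}\label{finite}
A finite irreducible $X$-module $M$ with $\dim M\le4^{k-3}$ is a summand of a Weil module.
\end{prop}

\begin{proof}
Assume $\dim M>1$, and let $A$ be a minimal normal subgroup of the projective image. By (F1), $M$ is isotypic under $A$. By Clifford theory, $M=M_1\otimes M_2$ as finite irreducible $X$-modules, with $M_1$ irreducible under $A$.

Suppose that $A\cong\F_p^d$. Its commutator pairing is nondegenerate, so $\dim M_1=p^{d/2}$ and $1<d<4k-4$. The action on $A$ is irreducible, so $A\cong H(\F_p)$ by Lemma \ref{small}. Then $p\le3$ and $M_1$ is a Weil module.

Otherwise $A$ is a product of nonabelian simple groups, and by (F1) there is only one. Its outer automorphism group is solvable, so $\Mod(X)$ surjects onto $A$ and acts on $M_1$ through it. Sporadic groups have order less than $4^{k-1}$, and the alternating group $A_m$ has minimal projective degree at least $m-1$ for $m\ge9$. So (F1) excludes both kinds. Exceptional groups of Lie type have modules of dimension at most $248$, and (F2) excludes them.

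Hence $A$ is classical over some $\F_q$, with natural module of dimension $d\ge2k$. By \cite{LS}, $\dim M_1\ge q^{d-4}\ge4^{k-2}$ unless $A=\PSp_d(q)$ with $q$ odd, in which case $\dim M_1\ge(q^{d/2}-1)/2$. So $A=\PSp_d(3)$ with $d<3k$. By Lemma \ref{small}, $A$ is the usual quotient $\PSp_{2k}(3)$. Every nontrivial irreducible representation of $\Sp_{2k}(3)$ of degree less than $(3^k-1)(3^k-3)/8$ is a summand of a Weil representation \cite{TZ}. This applies to $M_1$.

In all cases $\dim M_1\ge2^k$. If $\dim M_2>1$, the same argument gives $\dim M_2\ge2^k$, which is too large. So $M=M_1$.
\end{proof}

\section{Holomorphic results}\label{holo}

Let $F$ be as in Theorem \ref{main}, and let $V\subset L_\C$ be a nontrivial irreducible $\G$-submodule. By (F1), $\Gamma_1$ fixes its isomorphism class and each simple factor of $\G_\C$. By Schur's lemma, $V$ is an irreducible projective representation of $\Gamma_1$.

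For $c\subset R_b$, write the Jordan decomposition of $t_c$ on $V$ as $t_c=s_c(1+n_c)$. By \S\ref{lifts}, $t_c$ is unchanged if $b$ is replaced by a disjoint $\beta$-curve $b'$, provided that $c$ lies in a component of $S_g\setminus(b\cup b')$ of genus at least $4$. In particular the two boundary curves of $R_b$ have the same lift $t_b$. Every change of $b$ below is a sequence of such replacements.

\subsection{Restriction to subsurfaces}
Let $X$ have genus $k$ and $m$ boundary components. Call an irreducible $X$-module \emph{geometric} if, on a finite-index subgroup, it is the projectivization of a complex summand of a polarized integral weight one VHS on a finite \'etale cover of $\M_{k,m}$. Galois conjugates of geometric modules are geometric. Summands of such a VHS have determinant of finite order, so an infinite geometric module has a nonunitary Galois conjugate.

\begin{lemma}\label{hodge}
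Let $N$ be a geometric module or $V$.
\begin{enumerate}
\item The factors of $N$ on connected subsurfaces other than annuli are geometric.
\item If $N_1\boxtimes N_2$ is a factor for two disjoint subsurfaces, then $N_1$ or $N_2$ is unitary.
\item On $V$, each $s_c$ has finite projective order, and $n_cn_d=0$ if $i(c,d)=0$. Subsurfaces disjoint from $c$ act on $\Ima n_c$ with finite projective image.
\end{enumerate}
\end{lemma}

\begin{proof}
Pinch a multicurve and apply \cite{Sc}. The local monodromies are quasi-unipotent, and every nonnegative combination of their logarithms has square zero. The lowest and highest graded pieces of the weight filtration carry definite integral forms, so they have finite monodromy. The middle piece is a polarized integral weight one VHS on a finite cover of the boundary stratum. This gives (1) and (3).

On a product, an irreducible summand $N_1'\boxtimes N_2'$ of the middle piece carries a complex VHS, unique up to shift \cite[Prop.~1.13]{D2}. It is therefore the tensor product of those on $N_1'$ and $N_2'$. There are at most two Hodge types in total, so one factor has a single type and is unitary.
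\end{proof}

A \emph{test subsurface} of $X$ is a one-holed torus, or a four-holed sphere with nonseparating boundary curves and connected complement.

\begin{lemma}\label{test}
An infinite geometric module of genus $k\ge4$ has an infinite factor on a test subsurface.
\end{lemma}

\begin{proof}
Suppose not. Take a VHS all of whose irreducible summands are Galois conjugates of summands of the module. Its period map extends to a morphism from a finite cover of $\overline M_{k,m}$ to a Satake compactification \cite{Bo}. Pulling back an ample bundle and taking the norm gives a semiample class
\[ D=a\lambda+\sum b_i\psi_i-b_{\rm irr}\delta_{\rm irr}-\sum b_{j,I}\delta_{j,I} \]
on $\overline M_{k,m}$. By assumption, the period map is constant on all curves along which only a test subsurface varies. By the degree formulas in \cite[Thm.~2.1]{GKM}, this gives $b_{\rm irr}=0$ and $a-12b_{\rm irr}+b_{1,\emptyset}=0$. By the same theorem, nefness gives $b_{0,I}\ge0$, and $0\le b_{j,I}\le2b_{\rm irr}$ for $0<j<k$. Hence
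\[ D=\sum b_i\psi_i-\sum b_{0,I}\delta_{0,I}. \]

Fix a curve $C$ of genus $k-1$. Map $C\times C$ to $\overline M_{k,m}$ by placing the $i$-th marked point at the first coordinate, and attaching at the second a fixed genus one curve carrying the other marked points. Then $D$ pulls back to $b_i(p_1^*K_C+\Delta)$. In characteristic zero $p_1^*K_C+\Delta$ is not semiample \cite[Thm.~3.0]{Ke}, so $b_i=0$. Now $D$ is nef and $-D$ is effective, so $D=0$. The period map is then constant and the monodromy is finite, a contradiction.
\end{proof}

From now on, $X_0$ denotes a subsurface of some $R_b$ with genus $g-1$ and one boundary curve $\partial$.

\begin{lemma}\label{closed}
The image of $\Mod(X_0)$ in the automorphism group of a simple factor of $\G^{\rm ad}_\C$ is not virtually solvable. In particular, $V$ has an infinite $X_0$-factor.
\end{lemma}

\begin{proof}
Suppose it is. By Lemma \ref{gens}, the centralizer of $\Mod(X_0)$ surjects onto $\Gamma/\Gamma_1$. Taking conjugates under it and under Galois, we obtain a $\Gamma$-stable $\Q$-factor $\G_1\neq1$ of $\G^{\rm ad}$ on which the image is virtually solvable.

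The group $\G$ is normal in the generic Mumford--Tate group \cite{An}. So $\tilde F$ induces an equivariant holomorphic map to the Hermitian symmetric space of $\G_1$. The Bergman form pulls back to a semipositive form, with a class in $H^2(\Gamma,\mathbb R)$. The K\"ahler class is bounded, so this class vanishes on $\Mod(X_0)$, whose image is amenable.

Since $\Gamma$ contains the Torelli group, $H^2(\Gamma,\mathbb R)=\mathbb R\lambda$ \cite{P2}, and $\lambda$ is nonzero on $\Mod(X_0)$. So the class is zero, and the map is constant along complete curves. Such curves pass through a general point in a general direction, because the Satake boundary of $\M_g$ has codimension two. Thus the map is constant and the monodromy in $\G_1$ is finite. This contradicts its Zariski density.
\end{proof}

\subsection{The type of the monodromy}
A connected subsurface of a genus $k$ surface is \emph{large} if its genus is at least $k-20$. In what follows, Proposition \ref{finite} applies to every finite factor on a large subsurface.

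\begin{prop}\label{type}
Let $N$ be an infinite geometric $X$-module with $\dim N\le4^{k-250}$.
\begin{enumerate}
\item Let $X\setminus Y$ be large, and let $M\boxtimes N'$ be a factor for $Y\sqcup(X\setminus Y)$ with $N'$ infinite. Then $M$ occurs in a finite factor of $N$ on a large subsurface containing $Y$.
\item All finite factors of $N$ on large subsurfaces have the same type.
\item For nonseparating $a$, the operator $t_a$ is not semisimple.
\end{enumerate}
The same holds for $V$ with $X=R_b$, and the type does not depend on $b$.
\end{prop}

\begin{proof}
We use induction on $k$. The statement is empty for $k\le250$.

(1) By Lemma \ref{test}, $N'$ has an infinite factor $N_1$ on a test subsurface $S$. Then $M$ occurs in some $M'$ such that $N_1\boxtimes M'$ is a factor for $S\sqcup(X\setminus S)$. We show that $M'$ is finite. After Galois conjugation $N_1$ is nonunitary, so $M'$ is unitary by Lemma \ref{hodge}. There are $64$ disjoint translates of $S$. The translates of $N_1\boxtimes M'$ share no factor on their union, since each is nonunitary on just one of them. Hence $\dim M'\le\dim N/64\le4^{(k-3)-250}$. If $M'$ were infinite, (3) for $M'$ would contradict unitarity.

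(2) Take nine disjoint genus $4$ subsurfaces $B_i$, each a neighborhood of eight consecutive curves in the chain of generators. Every generator meets at most two of them. Consider a factor $M_1\boxtimes\dots\boxtimes M_9$ on $\bigsqcup B_i$, and apply (1) to $Y=B_i\sqcup B_j$. Either $M_i$ and $M_j$ are Weil factors of a common type, or the other seven are. As this holds for all $i,j$, at least seven of the $M_i$ have a common type. Call it the majority type; it is well defined by (W3).

Factors with different majority types differ in at least two positions. By the K\"unneth formula they have no nontrivial extensions. So $N$ is a direct sum indexed by majority types. Any seven of the $B_i$ define the same decomposition, so every generator preserves it. By irreducibility only one majority type occurs. Every large subsurface has a translate containing all the $B_i$, and (2) follows.

(3) Suppose that $t_a$ is semisimple. By (1) for an annulus and (2), its eigenvalues lie in $\{\zeta^{-\epsilon},\zeta^{1-\epsilon}\}$. Since $N$ is nontrivial, $p>1$. A one-holed torus acts through the quotient of the three-strand braid group by the cubes or the fourth powers of its generators. These quotients have orders $24$ and $96$.

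A factor on a test four-holed sphere has dimension at most $2$. If it has dimension $2$, each interior twist of the lantern has both eigenvalues. For $p=2$, the determinant of the lantern relation then gives $\zeta^3=\pm1$, which is false. For $p=3$, the projective image is an irreducible quotient of the virtually abelian $(3,3,3)$ triangle group. It has no subgroup of index two, so it is finite. This contradicts Lemma \ref{test}.

For $V$, (1) follows from the same statement for its $R_b$-factors, and (3) from Lemma \ref{closed}. The proof of (2) applies with the generators of $\Gamma_1$. Choosing the $B_i$ disjoint from $a_0$ shows, by Lemma \ref{gens}, that the type does not depend on $b$.
\end{proof}

From now on $(\zeta,\epsilon)$ is the type of $V$. If $\epsilon=1$, put $\theta=\zeta^{-1}$. In that case a twist acts by $\theta$ on label $0$, and by $1$ on the labels $\pm1$.

\subsection{Constraints on the labels}
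Let $Y\subset R_b$ be connected, of genus at most $3$, with at most two boundary curves and with $R_b\setminus Y$ connected. Call $E\subset V$ \emph{quiet} for $Y$ if it is one of the following:
\begin{itemize}
\item $\Ima n_c$, for a curve $c\subset\partial Y$;
\item a joint generalized eigenspace of the boundary twists of $Y$ whose eigenvalues cannot arise from \eqref{label} for $Y$.
\end{itemize}
By Lemma \ref{hodge} and Proposition \ref{type}, all $(R_b\setminus Y)$-factors of a quiet subspace are finite. They therefore have labels.

\begin{lemma}[\textbf{Sum rule}]\label{sum}
Let $\epsilon=1$, and let $E$ be quiet for $Y$. In each $(R_b\setminus Y)$-factor of $E$, the labels of $\partial Y$, oriented as boundary of the complement, sum to $2g-2+\chi(Y)$. If $\partial Y$ contains no $\beta$-curve, each value of the label on a given side of $b$ accounts for one third of $\dim E$.
\end{lemma}

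\begin{proof}
If $\partial Y$ contains a $\beta$-curve, it contains $b$, and the claim is \eqref{label}. Otherwise choose $\beta$-curves $b^0=b,b^1,\dots,b^8$ such that consecutive ones bound disjoint genus one subsurfaces missing $Y$. In a given factor, their labels form an arithmetic progression with nonzero difference. So one of them, say $b'$, has label $0$.

Restrict the factor to the large component of $S_g\setminus(Y\cup b\cup b')$. A factor of this restriction occurs in an $(R_{b'}\setminus Y)$-factor of $E$. That factor has the same labels on $\partial Y$, by (W2), and has $t_{b'}=\theta$. So both of its labels at $b'$ vanish, and \eqref{label} gives the sum.

Choose $\phi\in\Gamma$ fixing $Y$ pointwise, with $\phi(b^j)=b^{j+1}$ for $j<8$. Then $\phi^4\in\Gamma_1$ preserves $E$. So the generalized $\theta$-eigenspaces of $t_{b^0},t_{b^4},t_{b^8}$ in $E$ have equal dimensions. They correspond to the three values of the label of $b$.
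\end{proof}

\begin{lemma}\label{lantern}
Let $a\subset R_b$ be ordinary, and let $M\subset\Ima n_a$ be an irreducible $(R_b\setminus a)$-submodule. Let $\ell,\ell'$ be its labels at the two copies of $a$. Then either $\ell+\ell'=0$, or $\epsilon=1$ and $\ell=\ell'=-1$.
\end{lemma}

\begin{proof}
We first note the following. Suppose that $y\cup c$ and $c\cup y'$ bound genus $3$ subsurfaces of $R_b$ with disjoint interiors, and that $c$ is ordinary. Then in every joint eigenvalue on $V$, the eigenvalue of $t_c$ equals that of $t_y$ or that of $t_{y'}$. Indeed, a joint eigenspace on which $t_c$ and $t_y$ differ is quiet by (W4), and (W4) applies to $c\cup y'$ in its factors.

Both copies of $a$ give the same twist. So if $\ell+\ell'\ne0$, then $p=3$ and $\ell=\ell'\ne0$, and $M$ is a full Weil module by (W2). Take a test four-holed sphere $S\subset R_b$, with boundary $d_1,\dots,d_4$, that has $a$ as an interior lantern curve. By (W1) there is $0\ne w\in M$ on which all four $d_i$ have label $u=\ell-\epsilon$.

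Let $y$ bound, together with $d_i\cup d_j$, a genus $2$ subsurface outside $S$. By \eqref{label}, $y$ has label $2u+5\epsilon=-\ell$ on $w$. So $t_y=\zeta^{1-\epsilon}$ on the span of $w$ under the twists in $S$. By the first paragraph, each interior lantern twist has only the eigenvalue $\zeta^{1-\epsilon}$ on this span. Since $n_c^2=0$, an $S$-factor of the span has dimension $d\le2$. The determinant of the lantern relation gives $1=\zeta^{4d(u^2-\epsilon)}$, so $u^2=\epsilon$. With $\ell\ne0$, this forces $\epsilon=1$ and $\ell=-1$.
\end{proof}

\subsection{The standard case}

\begin{prop}\label{standard}
If $\epsilon=0$ or $3\nmid g$, then $V\cong H^\pm$.
\end{prop}

\begin{proof}
\emph{Step 1: $s_a=s_{a'}$ whenever $a,a'$ are nonseparating in $X_0$ and bound a genus $3$ subsurface $Y\subset X_0$.} Otherwise there is a nonzero quiet joint eigenspace $E$ on which $t_a$ and $t_{a'}$ have different eigenvalues.

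Let $\epsilon=1$. Lemma \ref{sum} applied to $\Ima n_a\ne0$ gives $\ell+\ell'=2g-2$. As $3\nmid g$, Lemma \ref{lantern} forces $g\equiv1\pmod3$. In a factor of $E$, the labels of $a$ and $a'$ then sum to $2g-8\equiv0$. So $t_a=t_{a'}$ there, a contradiction.

Let $\epsilon=0$. By Lemma \ref{lantern} and \eqref{label}, $t_\partial=1$ on $\Ima n_a$. By Proposition \ref{type}(3), the scalar $t_\partial$ is therefore $1$ on every infinite $X_0$-factor of $V$. By (W4), the unequal eigenvalues occur in such a factor. So $t_\partial=1$ on some $(R_b\setminus Y)$-factor of $E$. There $x_\partial=0$, so $x_a+x_{a'}=0$, again a contradiction.

\emph{Step 2: the $s_a$, for $a$ nonseparating in $X_0$, generate a finite subgroup of $\PGL(V)$.} Orient $a$. Let $a'$ bound with $a$ a genus one subsurface on its left, and let $a''$ bound with $a$ a disjoint genus two subsurface on its right. By Step 1, $s_{a'}=s_{a''}$. This operator commutes with the twists in $X_0\setminus a$ that miss one of the two subsurfaces, and these generate $\Mod(X_0\setminus a)$. So it depends only on $a$; call it $s_a^+$. Define $s_a^-$ by exchanging left and right. Then
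\[ (s_{a'}^-,s_{a'},s_{a'}^+)=(s_a,s_a^+,s_a^-). \]
Homologous nonseparating curves are joined by a sequence of bounding pairs, by \cite[Thm.~1.9]{P1} and the Birman exact sequence. We may refine these to genus one pairs. So the Torelli group of $X_0$ preserves the set $\{s_a^-,s_a,s_a^+\}$.

Let $\mathbf K\lhd\mathbf L\subset\PGL(V)$ be the Zariski closures of the images of the Torelli group and of $\Mod(X_0)$. Then $\mathbf K^0$ centralizes every $s_a$. A linear representation of $\Sp_{2g-2}(\Z)$ is the product of an algebraic representation and a commuting one with finite image \cite[\S16]{BMS}. So the $s_a$ generate a finite subgroup of $\mathbf L/\mathbf K$. The group they generate in $\PGL(V)$ thus has center of finite index, and hence finite commutator subgroup. It is linear and generated by elements of bounded order, so it is finite.

\emph{Step 3.} This finite group is normal in $\mathbf L$, so it commutes with $\mathbf L^0$. In particular it commutes with $n_d$ for every $d\subset X_0$. Any two intersecting generators of $\Gamma_1$ lie in some $X_0$. Hence $s_c$ and $n_d$ commute for all generators $c,d$. So $V=V_1\otimes V_2$, where twists act on $V_1$ by $1+n_c$ and on $V_2$ by $s_c$. The group $\Mod(X_0)$ has finite image on $V_2$, and $\G$ acts irreducibly on it. By Lemma \ref{closed}, $\dim V_2=1$. Lemma \ref{transv} now applies.
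\end{proof}

\subsection{The exceptional case}

\begin{prop}\label{count}
If $\epsilon=1$ and $3\mid g$, then $\dim V\ge(2g-2)3^g$.
\end{prop}

\begin{proof}
Proposition \ref{type} and Lemma \ref{sum} give the following.
\begin{itemize}
\item[(i)] Twists about ordinary curves and $\beta$-curves have eigenvalues in $\{1,\theta\}$.
\item[(ii)] For such a curve $a$, both copies of $a$ have label $-1$ in $\Ima n_a$. Indeed, the two labels have equal squares and sum to $2g-2\equiv1$.
\item[(iii)] A genus one bounding pair in $R_b$ never has the joint eigenvalue $(\theta,\theta)$. Indeed, this eigenspace is quiet, and $2g-4\not\equiv0$.
\end{itemize}
In a Weil module of this type, a one-holed torus acts through two noncommuting unitary reflections of $\C^3$. Its factors are therefore the trivial module $M_1$ and a two-dimensional module $M_2$. In particular $z=1$.

Choose $\beta$-curves $b_i$, $i\in\Z/(g-1)$, cutting $S_g$ into genus one pieces $Y_i$ with boundary $b_{i-1}\cup b_i$. Let $Q_i\subset Y_i$ be a one-holed torus with boundary $f_i$. We count joint generalized eigenspaces of the commuting operators $t_{b_j},t_{f_j}$. Given a joint eigenvalue, call $j$ \emph{marked} if $t_{b_j}$ has eigenvalue $\theta$. Within a Weil module, every third index is marked.

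\emph{First contribution.} We claim that $t_f\ne1$ when $f$ bounds a one-holed torus in $R_b$. Take a genus one subsurface with two ordinary boundary curves, cut into two pairs of pants by $a\cup d$. Take $0\neq w\in\Ima n_a$ with $x_d=0$. By (ii) and \eqref{label}, both boundary twists fix $w$, and so does $t_a$. The lantern obtained by cutting along $d$ has interior curves $a,a',f$ and boundary product $\theta^2$ on $w$. If $t_f=1$, then $t_{a'}w=\theta^2w$, contrary to (i).

The image of $n_{f_i}$ and the generalized eigenspaces of $t_{f_i}$ with eigenvalue other than $1$ are quiet, and one of them is nonzero. On each, $f_i$ has label $2g-3\equiv0$. So the generalized $\theta$-eigenspace $E_i$ of $t_{f_i}$ is nonzero. Taking determinants in the chain relation, whose right side is $\theta$, shows that its $Q_i$-factors have dimension divisible by $3$. Its $(R_b\setminus Q_i)$-factors have dimension $3^{g-2}$, and all three labels of $b$ occur. Thus $\dim E_i\ge3^g$. On $E_i$, the $t_{f_j}$ with $j\ne i$ have eigenvalue $1$.

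\emph{A lantern.} Let $S$ be the union of the pants $Y_i\setminus Q_i$ and pants in $Y_{i+1}$ bounded by $b_i,d,d'$, with $d,d'$ ordinary. Its boundary is $f_i,b_{i-1},d,d'$. Its interior curves are $b_i,a,a'$, where $a$ encloses $f_i,d$ and $a'$ encloses $f_i,d'$. The pairs $(b_i,b_{i-1})$, $(a,d)$ and $(a',d')$ are genus one bounding pairs.

Take $b$ to be a distant $b_j$. By (ii), \eqref{label} and Lemma \ref{sum}, $\Ima n_a$ has irreducible submodules in which the boundary labels of $S$ are
\[ (x_{f_i},x_{b_{i-1}},x_d,x_{d'})=(-1,0,0,-1)\quad\text{and}\quad(-1,-1,0,0). \]
Let $U$ be the span of such a submodule under the twists in $S$. On $U$, the product of the three interior twists is $\theta^2$, and two of them are unipotent by (iii). By (i), no $S$-factor of $U$ has dimension $1$. So each has dimension $2$. On it both unipotent twists are nontrivial, and the third twist has determinant $\theta$, hence eigenvalues $1$ and $\theta$.

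\emph{Second contribution.} With the first labels, $t_{b_i}$ is one of the unipotent twists, so $n_{b_i}\ne0$. Both $\Ima n_{b_i}$ and $V/\ker n_{b_i}$ are sums of Weil modules of $R_{b_i}$, and $\Ima n_{b_i}\subset\ker n_{b_i}$. They contribute at least $2\cdot3^{g-1}$. Here all $t_{f_j}$ have eigenvalue $1$. By (ii), consecutive marked indices differ by $3$, except for a gap of length $2$ from $i-1$ to $i+1$.

\emph{Third contribution.} With the second labels, $t_{b_i}$ has the eigenvalue $1$ on every $S$-factor of $U$. Put $Y'=Y_{i-2}\cup Y_{i-1}$. Under $Y'\sqcup Q_i$, the submodule generating $U$ contains $M'\boxtimes M_1$ and $M'\boxtimes M_2$, where $\dim M'=9$ and $b_{i-3}$ has label $0$. So both occur in the joint generalized eigenspace $(t_{b_{i-3}},t_{b_i})=(\theta,1)$. This space is quiet for $Y'\cup Y_i$, and its factors on the complement have dimension $3^{g-4}$. We obtain $9\cdot(1+2)\cdot3^{g-4}=3^{g-1}$ dimensions. Here again all $t_{f_j}$ have eigenvalue $1$, and the exceptional gap has length $5$, from $i-3$ to $i+2$.

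The three contributions, for all $i$, have distinct joint eigenvalues. Hence
\[ \dim V\ge(g-1)(3^g+2\cdot3^{g-1}+3^{g-1})=(2g-2)3^g.\qedhere \]
\end{proof}

\subsection{Finishing the proof}\label{finish}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that $3\mid g$ and that some $V$ has $\epsilon=1$. Its complex conjugate has type $(\bar\zeta,1)$, so it is not isomorphic to $V$. By Proposition \ref{count}, $2h\ge2\dim V\ge2(2g-2)3^g$.

Otherwise every $V$ is projectively $H^\pm$, by Proposition \ref{standard}. As $\G$ is semisimple, the two agree linearly on a finite-index subgroup. Writing $H^\pm_\Q$ for the Jacobian and Prym variations, we get on a finite cover
\[ L_\Q=L_0\oplus(H^+_\Q\otimes W^+)\oplus(H^-_\Q\otimes W^-), \]
where $L_0$ and $W^\pm$ have trivial monodromy. We conclude as in Hain's argument in \cite[\S3]{Fa}. By the theorem of the fixed part \cite{Sc}, this is a decomposition of VHS with $L_0$ and $W^\pm$ constant. Since $L$ has only the types $(1,0)$ and $(0,1)$, the $W^\pm$ have type $(0,0)$. So $F$ is standard.
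\end{proof}

Finally, let $g\ge305$ and $h\le g-1$, and let $F:\CR_g\to\A_h$ be nonconstant. Theorem \ref{main} gives $L_\Q\cong H^-_\Q$ on a finite cover. By Schur's lemma, the monodromy of $F$ is the Prym representation up to sign. The lattices preserved by $\Sp_{2g-2}(\Z)$ are all homothetic, so $F=\Prym$, whichever orbifold structures are used.

\end{document}
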